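\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\EE}{\mathscr E}
\newcommand{\VV}{\mathscr V}
\newcommand{\LL}{\mathscr L}
\newcommand{\TT}{\mathscr T}
\newcommand{\II}{\mathscr I}
\newcommand{\DD}{\mathscr D}
\newcommand{\pp}{\partial}
\newcommand{\vv}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{{\bf Weak Poincar\'e Inequalities and Stretched Exponential Convergence for H\"ormander Diffusion Processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
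A weak Poincar\'e inequality is derived for diffusion processes satisfying H\"ormander's condition with brackets of any length. When the coefficients and the confining energy are polynomial, or more generally semialgebraic and analytic, it yields a trichotomy. If H\"ormander's condition holds everywhere, the process converges to the Gibbs measure at a stretched exponential rate. If it holds somewhere, there are finitely many ergodic components, with polynomial convergence on each. If it holds nowhere, the transition probabilities are singular. In particular, convergence in total variation from every point is automatically stretched exponential. Applications include Lennard-Jones and Coulomb gases in which only one particle is coupled to a heat bath.
\end{abstract}

\noindent AMS subject Classification: 60H10, 37A25, 35H10, 14P10.\\
\noindent Keywords: Degenerate diffusion, weak Poincar\'e inequality, H\"ormander's condition, convergence rate, semialgebraic geometry.

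\section{Introduction}

Let $P_t$ be a Markov semigroup with invariant probability measure $\mu$ and energy form $\EE$, and write $\|f\|_\osc=\sup f-\inf f$. R\"ockner and Wang \cite{RW} estimated the convergence rate
$$\xi(t):=\sup_{\|f\|_\osc\le1}\Var_\mu(P_tf)$$
by means of the weak Poincar\'e inequality
\begin{equation}\label{WP}
\Var_\mu(f)\le\alpha(r)\EE(f,f)+r\|f\|_\osc^2,\qquad r>0.
\end{equation}
They proved that \eqref{WP} holds for every elliptic diffusion on a connected manifold, with $\alpha$ determined by local Poincar\'e constants and the tail of $\mu$. For degenerate diffusions \eqref{WP} usually fails. Consider the stochastic Hamiltonian system
\begin{equation}\label{HS}
\begin{cases}\dd q_i=p_i\,\dd t,\\
\dd p_i=-\nabla_{q_i}H\,\dd t+1_{\{i\in\mathcal B\}}\big(-p_i\,\dd t+\sqrt2\,\dd B^i_t\big),\end{cases}\qquad 1\le i\le N,
\end{equation}
where $H$ is the total energy and $\mathcal B$ is the set of particles coupled to the heat bath. Its energy form vanishes on all functions that do not depend on $(p_i)_{i\in\mathcal B}$.

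If $\mathcal B$ contains all particles, one commutator recovers the missing directions and the methods of hypocoercivity \cite{V,DMS} apply. Grothaus and Wang \cite{GW} combined these methods with weak Poincar\'e inequalities for the position and velocity marginals. They obtained sub-exponential rates under a growth condition on the Hessians and a symmetry condition on the kinetic energy. Their rates were improved in \cite{BSWW}; see also \cite{HW,BDZ}. Singular interactions, again with a heat bath on every particle, were treated in \cite{CG,HeM,LM}.

If $\mathcal B$ is a proper subset, longer brackets are needed, and the known rates come from an analysis of the high energy dynamics of each model. Oscillator networks converge exponentially when the interactions have a common degree which is at least that of the pinning \cite{CEHR}. For stronger pinning the spectral gap may be lost \cite{HM}. Chains of three and four rotors converge at a stretched exponential rate \cite{CEP,CE,CP}.

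The purpose of this paper is to extend the theory of \cite{RW} to all diffusions satisfying H\"ormander's condition, and to show that a stretched exponential rate needs no information on the high energy dynamics. On a connected open set $\Omega\subset\R^n$ consider
\begin{equation}\label{SDE}
\dd Z_t=X_0(Z_t)\,\dd t+\sqrt2\sum_{i=1}^mX_i(Z_t)\circ\dd B_t^i,\qquad L=X_0+\sum_{i=1}^mX_i^2,
\end{equation}
where $X_0,\dots,X_m$ are smooth vector fields. Let
$$\VV_1=\{X_1,\dots,X_m\},\qquad \VV_{l+1}=\VV_l\cup\{[X_i,Y]:\ 0\le i\le m,\ Y\in\VV_l\}.$$
The linear span $\II$ of $\bigcup_l\VV_l$ is the ideal generated by $X_1,\dots,X_m$ in the Lie algebra of $X_0,\dots,X_m$. Let $\rk(z)=\dim\{Y(z):Y\in\II\}$. Then
$$\Omega_*:=\{z\in\Omega:\ \rk(z)=n\}$$
is the set where the parabolic H\"ormander condition holds. In place of $\EE$ we use the Dirichlet form of $P_1^*P_1$,
$$\EE_1(f):=\mu(f^2)-\mu\big((P_1f)^2\big).$$

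A set or function is called \emph{tame} if it is definable in the o-minimal structure $\R_{\rm an}^\R$ of \cite{M}. All semialgebraic sets and functions are tame, and so are real powers of positive tame functions. The reader may replace ``tame'' by ``semialgebraic'' throughout. Our assumption is as follows.

\begin{enumerate}
\item[$(H)$] The set $\Omega$ is tame, and $X_0,\dots,X_m$ and $H:\Omega\to\R$ are real analytic and tame. The sublevel sets of $H$ are compact. The solution of \eqref{SDE} is non-explosive, and $\mu(\dd z)=\e^{-H(z)}\dd z$ is an invariant probability measure.
\end{enumerate}

\begin{thm}\label{T1}
Assume $(H)$.
\begin{enumerate}
\item[$(1)$] The following statements are equivalent:
\begin{enumerate}
\item[{\rm(i)}] $\Omega_*=\Omega$;
\item[{\rm(ii)}] $\lim_{t\to\infty}\|P_t(z,\cdot)-\mu\|_{\rm TV}=0$ for every $z\in\Omega$;
\item[{\rm(iii)}] there exist $a,C>0$ such that
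$$\|P_t(z,\cdot)-\mu\|_{\rm TV}\le C\exp\big(H(z)-t^a\big),\qquad t\ge0,\ z\in\Omega.$$
\end{enumerate}
If they hold, then for some $a,C,M>0$, all bounded measurable $f$ and all $r,t>0$,
\begin{equation}\label{MAIN}
\Var_\mu(f)\le C\log^M(\e+r^{-1})\,\EE_1(f)+r\|f\|_\osc^2,\qquad \xi(t)\le C\e^{-t^a}.
\end{equation}
\item[$(2)$] If $\Omega_*\ne\emptyset$, then $\mu(\Omega_*)=1$ and $\Omega_*$ has finitely many connected components. Each component $\Omega'$ is invariant for the process, and the rate $\xi'$ of convergence to $\mu(\cdot\,|\Omega')$ satisfies $\xi'(t)\le Ct^{-a}$ for some $a,C>0$.
\item[$(3)$] If $\Omega_*=\emptyset$, then for $\mu$-a.e.\ $z$ and all $t\ge0$ the measure $P_t(z,\cdot)$ is singular with respect to $\mu$.
\end{enumerate}
\end{thm}

By (iii), the mixing time from $z$ is at most polynomial in the initial energy. The upper bounds come from the next result, which also covers heavy tails. Put
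$$W(z):=1+|z|+\frac1{\dist(z,\R^n\setminus\Omega)},$$
where the last term is $0$ if $\Omega=\R^n$.

\begin{thm}\label{T2}
Let $\Omega$ be tame and let $X_0,\dots,X_m$ be analytic and tame, with $\Omega_*=\Omega$. Suppose that \eqref{SDE} is non-explosive and has an invariant probability measure $\mu=\omega\e^{-H}\dd z$, where $\omega>0$ and $H$ are analytic and tame and $H$ is bounded below. Then there is $M>0$ such that, for all large $R$ and all bounded measurable $f$,
\begin{equation}\label{WR}
\Var_\mu(f)\le R^M\EE_1(f)+32\,\mu(W>R)\|f\|_\osc^2.
\end{equation}
Consequently, $\xi(t)\le C\big(\e^{-\sqrt t}+\mu(W>t^a)\big)$ for some $a,C>0$ and all $t\ge0$.
\end{thm}

\paragraph{Remark 1.1.}
(1) If $\Omega=\R^n$ and $X_0,\dots,X_m,H$ are polynomials, the exponent $a$ in Theorem \ref{T1}(1) can be chosen to depend only on $n$, $m$ and the degrees.

(2) The form of the rates is optimal. Under $(H)$, the best exponent in \eqref{MAIN} can be arbitrarily small, by Example 1.1(A). In Theorem \ref{T1}(2) the decay can be slower than any given power of $t$. Without tameness, \eqref{MAIN} fails even for an analytic elliptic diffusion on $\R$ with Gaussian $\mu$. These claims and (1) are proved in Section 3.

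(3) We do not determine the best exponent for a given model, and the one provided by the proof is small. Where \cite{GW,BSWW} apply, their explicit exponents are preferable. We also need to know the form of $\mu$, so heat baths at different temperatures, which are allowed in \cite{CEHR,HM,CEP,CE}, are not covered.

(4) The closest earlier work in method is \cite{BL1}, where a quantitative H\"ormander inequality and a weak Poincar\'e argument give the small noise spectral gap of fully damped systems. Our subelliptic estimate follows Kohn \cite{K}, whose method was used with polynomial weights in \cite{EH}. Averaging the dissipation over time is the idea of \cite{AAMN}, and weak Poincar\'e inequalities for $P^*P$ appear in \cite{ALPW}. What is added here is a comparison with the elliptic inequality at polynomial cost (Theorem \ref{T3}), and the use of tame geometry to bound this cost and to exclude metastability at infinity.

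\paragraph{Example 1.1.} In each of the following cases $(H)$ holds, after adding a constant to $H$, and $\Omega_*=\Omega$. Hence (iii) and \eqref{MAIN} are valid.

\medskip\noindent
{\bf (A)} \emph{A gas with one thermostatted particle.} Let $N,d\ge2$ and consider \eqref{HS} with $\mathcal B=\{1\}$ and
$$H(q,p)=\sum_{i=1}^N\Big(\frac{|p_i|^2}2+V(q_i)\Big)+\sum_{i<j}\Phi(|q_i-q_j|),$$
on the set where $q_1,\dots,q_N\in\R^d$ are distinct. Here $V$ is a polynomial tending to $\infty$ at infinity, and $\Phi$ is analytic, tame and bounded below on $(0,\infty)$, with $\Phi(0+)=\infty$. The Coulomb potential $r^{-1}$ and the Lennard-Jones potential $r^{-12}-r^{-6}$ are included.

If moreover $V(x)=|x|^2/2$ and $\Phi'(r)=O(r^{-\kappa-1})$ as $r\to\infty$ for some $\kappa>0$, then
\begin{equation}\label{LOW}
\xi(t)\ge c\exp\big(-Ct^{2/\kappa}\big),\qquad t\ge0,
\end{equation}
for some $c,C>0$. Thus the harmonically trapped Lennard-Jones gas satisfies
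$$c\,\e^{-Ct^{1/3}}\le\xi(t)\le C\e^{-t^a}.$$
We know of no earlier rate for a gas with singular interactions and a single thermostatted particle.

\medskip\noindent
{\bf (B)} \emph{Polynomial networks.} Consider \eqref{HS} with $q_i\in\R$ and
$$H=\sum_i\Big(\frac{p_i^2}2+V_i(q_i)\Big)+\sum_{i\sim j}V_{ij}(q_i-q_j)$$
on a finite connected graph. Assume that the potentials are polynomials, $\deg V_{ij}\ge2$, and $H\to\infty$ at infinity. Assume also that $\mathcal B$ controls the graph in the sense of \cite{CEHR}: all vertices are reached from $\mathcal B$ by repeatedly adding a vertex which is the only missing neighbour of one already present. No relation between the degrees of the potentials is required.

\medskip\noindent
{\bf (C)} \emph{The Lorenz--96 model with two damped modes.} For $n\ge4$ and indices modulo $n$, let
$$\dd Z^j=(Z^{j+1}-Z^{j-2})Z^{j-1}\dd t+1_{\{j\in\{1,2\}\}}\big(-Z^j\dd t+\sqrt2\,\dd B^j_t\big),$$
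with $H(z)=|z|^2/2$. See \cite{BL2} for other partially damped systems of this type.

\medskip
Section 2 contains a general comparison theorem for smooth coefficients. In Section 3 we deduce Theorems \ref{T1} and \ref{T2} from it and verify the examples.

\section{A general framework}

In this section the vector fields are only smooth. We assume that $\Omega_*=\Omega$, that \eqref{SDE} is non-explosive, and that $\mu=\rho\,\dd z$ is an invariant probability measure with $\rho$ smooth and positive. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and $\Gamma(f)=\sum_{i=1}^m(X_if)^2$.

\subsection{Main result}

Fix integers $l,k\ge1$. For $K\ge12$, a point $z$ is called \emph{$K$-regular} if $B(z,5/K)\subset\Omega$ and, on this ball,
\begin{equation}\label{REG}
\max_{0\le i\le m,\ |\beta|\le k}|\pp^\beta X_i|\le K,\qquad|\nabla\log\rho|\le K,\qquad\sum_{Y\in\VV_l}YY^{\rm T}\ge K^{-1}{\rm Id}.
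\end{equation}

\begin{thm}\label{T3}
There exist $k,C,M\ge1$, depending only on $n,m,l$, such that the following statements hold for all bounded measurable $f$.
\begin{enumerate}
\item[$(1)$] Let $U$ be a Borel set of $K$-regular points. Suppose that for some $\alpha\ge1$ and $r\ge0$,
\begin{equation}\label{ELL}
\Var_\mu(g)\le\alpha\,\mu(1_U|\nabla g|^2)+r\|g\|_\osc^2,\qquad g\in C_b^1(\R^n).
\end{equation}
Then, with $r'=16\big(r+\mu(\Omega\setminus U)\big)$,
\begin{gather}
\Var_\mu(f)\le CK^M\alpha\,\EE_1(f)+r'\|f\|_\osc^2,\label{DEG}\\
\xi(t)\le\exp\Big(-\frac{\lfloor t\rfloor}{CK^M\alpha}\Big)+r',\qquad t\ge0.\label{RATE}
\end{gather}
\item[$(2)$] If $z$ is $K$-regular, then $|P_{1/2}f(z)-\mu(f)|^2\le CK^M\rho(z)^{-1}\Var_\mu(f)$.
\end{enumerate}
\end{thm}

Taking for $U$ a large connected, smooth, relatively compact domain, and then $l$ and $K$ large, we see that a weak Poincar\'e inequality for $\EE_1$ holds for every such diffusion. This is the degenerate counterpart of \cite[Theorem 3.1]{RW}. If all points are $K$-regular for one $K$, then $\EE_1$ inherits the rate function of the elliptic form $\mu(|\nabla g|^2)$, up to constants.

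In the rest of this section $C$ and $M$ depend only on $n,m,l$ and may change from line to line. Each estimate uses a number of derivatives of the coefficients that depends only on these integers, and $k$ is chosen larger than all these numbers.

\subsection{Preparations}

We work on $\R^{1+n}$ with Lebesgue measure. Let $\|\cdot\|_\tau$ be the Sobolev norm of order $\tau$ and $\la\cdot,\cdot\ra$ the $L^2$ inner product. Let $\TT$ be the class of operator families
$$Tv(x)=\int b_h(x,y)\,v(x-hy)\,\dd y,\qquad 0<h\le1,$$
whose symbol $b_h$ is supported in $\{|y|\le1\}$ and has derivatives bounded uniformly in $h$. These operators are uniformly bounded on $L^2$. For a vector field $Y=\sum_jY^j\pp_j$ with bounded derivatives, integration by parts in $y$ shows that $hYT$ and $[Y,T]$ belong to $\TT$, with respective symbols
$$\sum_jY^j(x)\,(h\pp_{x_j}+\pp_{y_j})b_h,\qquad
\sum_j\Big\{Y^j(x)\pp_{x_j}b_h+\pp_{y_j}\Big(b_h\,\frac{Y^j(x)-Y^j(x-hy)}h\Big)\Big\}.$$

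The first lemma is Kohn's bracket argument \cite{K} at the single frequency $1/h$. It does not assume that the brackets span, and for this reason its constant is uniform.

\begin{lem}\label{L1}
Let $Y_0,\dots,Y_m$ be smooth real vector fields on $\R^{1+n}$ with bounded derivatives, and let $\LL=Y_0+\sum_{i=1}^mY_i^2$ and $s=4^{-l}$. Let $Y$ be $Y_0$ or an element of the family $\VV_l$ built from $Y_0,\dots,Y_m$. Then for $T\in\TT$,
$$\|hYTv\|_0\le C'h^s\big(\|v\|_0+\|\LL v\|_0\big),\qquad v\in C_c^\infty(\R^{1+n}),$$
where $C'$ depends only on $n,m,l$ and on bounds for the $C^k$ norms of the $Y_i$ and of the symbol of $T$.
\end{lem}

\begin{proof}
Since $Y_i^*=-Y_i-{\rm div}\,Y_i$, every Schwartz function $w$ satisfies
\begin{equation}\label{EN}
\sum_{i=1}^m\|Y_iw\|_0^2\le2|\la\LL w,w\ra|+C'\|w\|_0^2.
\end{equation}
Assume $\|v\|_0+\|\LL v\|_0\le1$, and call $w$ \emph{admissible} if $w=Tv$ with $T\in\TT$. If $w$ is admissible, so is $hYw$ for every bracket $Y$ of the fields. By \eqref{EN} and the identity
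\begin{equation}\label{COM}
[\LL,T]=[Y_0,T]+\sum_{i=1}^m\big(2[Y_i,T]Y_i+[Y_i,[Y_i,T]]\big),
\end{equation}
the norms $\|w\|_0$, $\|\LL w\|_0$ and $\|Y_iw\|_0$, $i\ge1$, are $O(1)$ for admissible $w$.

Say that $Y$ has \emph{gain} $\theta\in(0,1]$ if $\|hYw\|_0=O(h^\theta)$ for all admissible $w$. The fields $Y_1,\dots,Y_m$ have gain $1$. The field $Y_0$ has gain $1/2$, because $w'=hY_0w$ is admissible and
$$\|w'\|_0^2=h\la\LL w,w'\ra-h\sum_{i=1}^m\la Y_iw,Y_i^*w'\ra=O(h).$$

Suppose that $Y$ has gain $\theta$. We claim that for admissible $w,w'$,
\begin{equation}\label{PAIR}
\la hYw,Y_iw'\ra=O(h^{\theta/2}),\qquad0\le i\le m.
\end{equation}
This is clear for $i\ge1$. Applying \eqref{EN} to the admissible function $hYw$ gives $\|Y_j^*(hYw)\|_0=O(h^{\theta/2})$ for $j\ge1$. Hence
$$\la hYw,Y_0w'\ra=\la hYw,\LL w'\ra-\sum_{j=1}^m\la Y_j^*(hYw),Y_jw'\ra=O(h^{\theta/2}),$$
which proves \eqref{PAIR}.

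Now let $0\le i\le m$ and $w'=h[Y_i,Y]w$. Then
\begin{align*}
\|w'\|_0^2&=\la hYw,Y_i^*w'\ra-\la Y_iw,hY^*w'\ra\\
&=-\la hYw,Y_iw'\ra+\la Y_iw,hYw'\ra-\la hYw,({\rm div}\,Y_i)w'\ra+\la hY_iw,({\rm div}\,Y)w'\ra.
\end{align*}
The first two terms are $O(h^{\theta/2})$ by \eqref{PAIR}, the third is $O(h^\theta)$, and the last is $O(h^{1/2})$. So $[Y_i,Y]$ has gain $\theta/4$. The lemma follows after at most $l-1$ steps, each of which uses a bounded number of derivatives of the symbols and the fields.
\end{proof}

Fix a smooth probability density $\eta$ supported in the unit ball of $\R^{1+n}$, and let $J_hv(x)=\int\eta(y)v(x-hy)\,\dd y$. The next lemma splits a solution into high and low frequencies. The high frequencies are small, and the low frequencies are controlled by the dissipation alone.

\begin{lem}\label{L2}
Let $z$ be $K$-regular and $0<h\le1/K$. Put
$$Q=(0,1)\times B(z,5/K),\qquad Q'=[\tfrac13,\tfrac23]\times B(z,1/K).$$
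Every smooth solution of $\pp_tu=Lu$ on $Q$ satisfies, with integrals taken with respect to Lebesgue measure,
\begin{align}
\int_{Q'}|u-J_hu|^2&\le CK^Mh^{2s}\int_Q\big(u^2+\Gamma(u)\big),\label{HIGH}\\
\sup_{Q'}|\nabla_zJ_hu|^2&\le C(K/h)^M\int_Q\Gamma(u),\label{LOWF}\\
u(\tfrac12,z)^2&\le CK^M\int_Q\big(u^2+\Gamma(u)\big).\label{POINT}
\end{align}
\end{lem}

\begin{proof}
All cut-off functions below have derivatives of order $j$ bounded by $C_jK^j$.

(a) Take $\psi\in C_c^\infty(B(z,5/K))$ equal to $1$ on $B(z,4/K)$. Let $\vv=K^{-k-1}$ and
$$Y_0=\vv^2\psi\,(X_0-\pp_t),\qquad Y_i=\vv\psi X_i,\quad1\le i\le m.$$
These fields have $C^k$ norms at most $C$. On $\R\times B(z,4/K)$ we have $\LL=\vv^2(L-\pp_t)$, and the brackets of the $Y_i$ are powers of $\vv$ times those of the $X_i$. So \eqref{REG} gives on this set
$$|\nabla_{t,z}w|^2\le CK^M\sum_Y|Yw|^2,$$
where $Y$ runs over the fields in Lemma \ref{L1}.

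Let $v\in C_c^\infty(\R\times B(z,3/K))$. We have $h\pp_hJ_hv=-\sum_jh\pp_jT^jv$, where $T^j\in\TT$ has symbol $y_j\eta(y)$, and $T^jv$ is supported in $\R\times B(z,4/K)$. Lemma \ref{L1} therefore bounds $\|\pp_hJ_hv\|_0$ by $CK^Mh^{s-1}(\|v\|_0+\|\LL v\|_0)$. Integrating in $h$, we get
\begin{equation}\label{SUB}
\|v-J_hv\|_0\le CK^Mh^s\big(\|v\|_0+\|\LL v\|_0\big),\qquad0<h\le1/K.
\end{equation}
Choose $\chi\in C_c^\infty((0,1)\times B(z,3/K))$ equal to $1$ on $[\frac14,\frac34]\times B(z,2/K)$, and take $v=\chi u$. Then $\LL v=u\LL\chi+2\sum_{i\ge1}(Y_i\chi)(Y_iu)$, and $v-J_hv=u-J_hu$ on $Q'$. This proves \eqref{HIGH}.

(b) Let $G=\sum_{Y\in\VV_l}YY^{\rm T}$. On $B(z,5/K)$ we have $\pp_{z_j}=\sum_{Y\in\VV_l}(G^{-1}Y)_jY$. By \eqref{REG}, the coefficients $(G^{-1}Y)_j$ and their derivatives up to order $l$ are bounded by $CK^M$.

Since $\pp_t$ commutes with the $X_i$, each $Y\in\VV_l$ is a linear combination of products of at most $l$ of the operators $X_0-\pp_t,X_1,\dots,X_m$. Applied to $u$, the rightmost factor of such a product gives either $X_iu$ with $i\ge1$, or $(X_0-\pp_t)u=-\sum_{i\ge1}X_i(X_iu)$. Hence
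$$\pp_{z_j}u=\sum_{i=1}^mD_{ji}(X_iu),$$
where the $D_{ji}$ are differential operators of order at most $l$ whose coefficients are bounded by $CK^M$ in $C^l$. We apply $J_h$, move $D_{ji}$ onto the kernel of $J_h$ by integration by parts, and use the Cauchy--Schwarz inequality. This gives \eqref{LOWF}.

(c) The Fourier transform of $\eta$ stays away from $1$ outside the unit ball. So \eqref{SUB}, summed over dyadic $h$, yields with $\sigma=s/2$
\begin{equation}\label{SOB}
\|v\|_\sigma\le CK^M\big(\|v\|_0+\|\LL v\|_0\big),\qquad v\in C_c^\infty(\R\times B(z,3/K)).
\end{equation}
We iterate this in the usual way. Recall that the norm of a pseudodifferential operator between Sobolev spaces is bounded by finitely many seminorms of its symbol. Let $\Lambda=(1-\Delta)^{1/2}$ and
$$\mathcal N_\tau(v)=\|v\|_\tau+\sum_{i=1}^m\|Y_iv\|_\tau,\qquad0\le\tau\le n+2.$$
By the identity \eqref{COM}, the commutator of $\LL$ with $\Lambda^\tau$ or $\chi\Lambda^\tau$ has the form $D_0+\sum_{i\ge1}D_iY_i$, with all $D_i$ of order $\tau$.

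Let $v$ be supported in $\{\chi=1\}$. Then $\Lambda^\tau v=\chi\Lambda^\tau v+[\Lambda^\tau,\chi]v$, and \eqref{SOB} applied to $\chi\Lambda^\tau v$ gives
$$\|v\|_{\tau+\sigma}\le CK^M\big(\mathcal N_\tau(v)+\|\LL v\|_\tau\big).$$
For $w=\Lambda^{\tau+\sigma/2}v$ we have
$$|\la\LL w,w\ra|\le\|\LL w\|_{-\sigma/2}\|w\|_{\sigma/2}\le C\big(\mathcal N_\tau(v)+\|\LL v\|_\tau\big)\|v\|_{\tau+\sigma}.$$
Together with \eqref{EN}, these two estimates imply
$$\mathcal N_{\tau+\sigma/2}(v)\le CK^M\big(\mathcal N_\tau(v)+\|\LL v\|_\tau\big).$$
If $\chi_1,\chi_2$ are cut-offs supported in $\{\chi=1\}$ and $\chi_2=1$ near the support of $\chi_1$, it follows that
$$\mathcal N_{\tau+\sigma/2}(\chi_1u)\le CK^M\mathcal N_\tau(\chi_2u).$$
Starting from $\tau=0$ and using nested cut-offs equal to $1$ near $(\frac12,z)$, we reach $\tau>(n+1)/2$ in a bounded number of steps. Sobolev's embedding gives \eqref{POINT}.
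\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\begin{proof}
We may assume $\mu(f)=0$ and $\|f\|_\osc\le1$. Then $u_t:=P_tf$ satisfies $|u_t|\le1$. By H\"ormander's theorem, $u$ is a smooth solution of $\pp_tu=Lu$ on $(0,\infty)\times\Omega$; see \cite{Ho,IK}. Let $Z_0$ have law $\mu$. For $0\le t<1$, the process $u_{1-t}(Z_t)$ is a bounded martingale with quadratic variation $2\int_0^t\Gamma(u_{1-\tau})(Z_\tau)\,\dd\tau$. Taking expectations, we obtain
\begin{equation}\label{DIS}
2\int_0^1\mu(\Gamma(u_t))\,\dd t\le\EE_1(f)\le\|f\|^2.
\end{equation}
If $z$ is $K$-regular, then $\e^{-5}\le\rho/\rho(z)\le\e^5$ on $B(z,5/K)$. So assertion (2) follows from \eqref{POINT} and \eqref{DIS}.

To prove (1), extend $u$ by zero outside $(0,1)\times\Omega$ and put $g_t=(J_hu)(t,\cdot)$. Then $g_t\in C_b^1(\R^n)$ and $|g_t|\le1$. Let $\{z_j\}$ be a maximal $1/K$-separated subset of $U$. The balls $B(z_j,1/K)$ cover $U$, and the overlap of the balls $B(z_j,5/K)$ is bounded in terms of $n$. Multiply \eqref{HIGH} and \eqref{LOWF} at $z_j$ by $\rho(z_j)$, sum over $j$, and use \eqref{DIS}. This gives
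\begin{align*}
\int_{1/3}^{2/3}\mu\big(1_U|u_t-g_t|^2\big)\dd t&\le CK^Mh^{2s}\|f\|^2,\\
\int_{1/3}^{2/3}\mu\big(1_U|\nabla g_t|^2\big)\dd t&\le C(K/h)^M\EE_1(f).
\end{align*}
We take for $h$ a small constant times a negative power of $K$, so that $h\le1/K$ and the first right-hand side is at most $\|f\|^2/12$. After changing $C$ and $M$, the second is at most $CK^M\EE_1(f)$.

For $t\in[\frac13,\frac23]$, inequality \eqref{ELL} gives
\begin{align*}
\|P_1f\|^2\le\Var_\mu(u_t)&\le2\|u_t-g_t\|^2+2\Var_\mu(g_t)\\
&\le2\mu\big(1_U|u_t-g_t|^2\big)+8\mu(\Omega\setminus U)+2\alpha\mu\big(1_U|\nabla g_t|^2\big)+8r.
\end{align*}
Averaging over $t$, we find
$$\|f\|^2-\EE_1(f)=\|P_1f\|^2\le\tfrac12\|f\|^2+CK^M\alpha\,\EE_1(f)+\tfrac12r',$$
which implies \eqref{DEG}.

Finally, let $A=CK^M\alpha\ge1$ and $v_j=\|P_jf\|^2$. Applying \eqref{DEG} to $P_jf$ gives $v_j\le A(v_j-v_{j+1})+r'$, that is, $v_{j+1}-r'\le(1-A^{-1})(v_j-r')$. Since $v_0\le1$ and $\xi$ is non-increasing, \eqref{RATE} follows.
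\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We use the following properties of tame sets and functions; see \cite{M,DM} and \cite[Chapters 3 and 9]{D}.

\begin{enumerate}
\item[$(T1)$] Sets and functions defined from tame ones by first order formulas are tame. This includes derivatives, suprema, infima and distance functions.
\item[$(T2)$] A tame set is a finite union of tame connected analytic submanifolds. Its connected components are tame and path connected. In a tame family $(A_\lambda)$ the number of components is bounded, and the relation ``$z$ and $z'$ lie in the same component of $A_\lambda$'' is tame in $(z,z',\lambda)$.
\item[$(T3)$] If $H:\Omega\to\R$ is continuous and tame, then for large $E_1$ there is a homeomorphism of $\{H\ge E_1\}$ onto $[E_1,\infty)\times\{H=E_1\}$ whose first component is $H$. This is Hardt's triviality theorem.
\item[$(T4)$] A tame function $F:(R_0,\infty)\to\R$ satisfies $|F(R)|\le R^M$ for some $M$ and all large $R$.
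\end{enumerate}

From now on constants may depend on the model, but not on $R$, $t$, the initial point or the test functions. The first lemma is in the spirit of Nagano's theorem \cite{N}; see also \cite{IK}.

\begin{lem}\label{L3}
Let $X_0,\dots,X_m$ be analytic and tame, and let \eqref{SDE} be non-explosive. Then there is $l$ such that $\VV_l(z)$ spans a space of dimension $\rk(z)$ for every $z\in\Omega$. Moreover, for every initial point, $\rk(Z_t)$ is almost surely constant in $t$.
\end{lem}

\begin{proof}
Fix $1\le j\le n$, and let $\DD$ be the set of all $j\times j$ minors formed from $j$ elements of $\bigcup_l\VV_l$. These functions are analytic and tame, and their common zero set is $\{\rk<j\}$.

We show that for every tame $A\subset\Omega$, finitely many elements of $\DD$ have the same common zeros in $A$ as all of $\DD$. We use induction on $\dim A$. By $(T2)$ we may assume that $A$ is a connected analytic manifold. Then either all of $\DD$ vanishes on $A$, or some element has a zero set of smaller dimension in $A$, to which the induction hypothesis applies. Taking $A=\Omega$ for each $j$ gives the first assertion.

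The derivative of a vector field $Y$ along $X_i$ is $[X_i,Y]+(\nabla X_i)Y$. Hence, for $D\in\DD$, the function $X_iD$ is a finite combination of elements of $\DD$ with analytic coefficients. The ring of analytic germs at a point is Noetherian. So every point has a neighbourhood $O$ on which
$$X_i{\bf D}=A_i{\bf D},\qquad0\le i\le m,$$
where ${\bf D}$ is a finite vector of elements of $\DD$ with zero set $\{\rk<j\}$, and the $A_i$ are matrices bounded in $C^1(O)$.

While the process stays in $O$, the vector ${\bf D}(Z_t)$ solves a linear stochastic differential equation with bounded coefficients. It is therefore either always zero or never zero. Apply this from every rational time and for each $O$ in a countable cover of $\Omega$. Since paths are continuous, $1_{\{\rk(Z_t)<j\}}$ is almost surely locally constant in $t$, and hence constant.
\end{proof}

Assume now the hypotheses of Theorem \ref{T2}. Fix $l$ as in Lemma \ref{L3} and $k$ as in Theorem \ref{T3}. Let $\rho=\omega\e^{-H}$ and $U_R=\{W\le R\}$, a compact subset of $\Omega$. By $(T1)$ and $(T4)$, every continuous tame function on $\Omega$ is bounded on $U_R$ by a power of $R$, for large $R$. This applies to $\omega^{\pm1}$, to $\nabla\log\rho$, to the derivatives of the $X_i$, and to the inverse of the matrix $\sum_{Y\in\VV_l}YY^{\rm T}$. Since $B(z,1/(2R))\subset U_{4R}$ for $z\in U_R$, we obtain $M_0\ge2$ such that
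\begin{equation}\label{TREG}
\text{for all large $R$, every point of $U_R$ is $R^{M_0}$-regular.}
\end{equation}

It remains to prove \eqref{ELL} with a polynomial constant. This needs an argument because $\rho$ may vary by an exponentially large factor on $U_R$. We use paths, as in \cite{HKS}, and the point is that a tame energy has no high barriers at infinity.

\begin{lem}\label{L4}
There is $M\ge1$ such that for all large $R$,
$$\Var_\mu(g)\le R^M\mu\big(1_{U_{R^M}}|\nabla g|^2\big)+\mu(W>R)\|g\|_\osc^2,\qquad g\in C_b^1(\R^n).$$
\end{lem}

\begin{proof}
(a) Fix $z_0\in\Omega$ and take $E_1$ as in $(T3)$. Every point of $\{H>E_1\}$ is joined to $\{H=E_1\}$ by a path along which $H$ decreases. The set $\{H\le E_1\}$ has finitely many path components, and we join each of them to $z_0$ by a fixed path in $\Omega$. Since $H$ is bounded below, there is $C_0$ such that every $z\in\Omega$ is joined to $z_0$ by a path in $\{H<H(z)+C_0\}$.

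Let $\Theta(R)$ be the infimum of all $R'$ such that every $z\in U_R$ lies in the same component as $z_0$ of the open set
$$S(z,R')=\{z'\in\Omega:\ H(z')<H(z)+C_0,\ W(z')<R'\}.$$
Each $z$ has this property for some $R'$, and the same $R'$ works for all nearby points. By compactness $\Theta(R)<\infty$. By $(T1)$ and $(T2)$ the function $\Theta$ is tame. So $(T4)$ gives $M_1\ge1$ such that $\Theta(R)<R_1:=R^{M_1}$ for large $R$. Thus every $z\in U_R$ is joined to $z_0$ by a path $\gamma_z\subset U_{R_1}$ along which, by the bounds on $\omega^{\pm1}$,
\begin{equation}\label{PATH}
\rho\ge R^{-M}\rho(z).
\end{equation}

(b) Let $K=R_1^{M_0}$, and let $\{z_0,\dots,z_J\}$ be a maximal $1/K$-separated subset of $U_{R_1}$ containing $z_0$. Then $J\le R^M$. The balls $B_j=B(z_j,3/K)$ lie in $U_{4R_1}$, and $\rho$ varies by a bounded factor on each of them.

Let $g_j$ be the Lebesgue mean of $g$ on $B_j$, and let $\mathcal G=\mu(1_{U_{4R_1}}|\nabla g|^2)$. The Poincar\'e inequality on a ball gives
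\begin{equation}\label{BALL}
\mu\big(1_{B_j}|g-g_j|^2\big)\le C\mathcal G.
\end{equation}
If $|z_i-z_j|<2/K$, then $B(z_i,1/K)\subset B_i\cap B_j$, and hence
\begin{equation}\label{NEXT}
\mu(B_i)|g_i-g_j|^2\le C\mathcal G.
\end{equation}

Suppose that $B(z_j,1/K)$ contains a point $z\in U_R$. The balls $B(z_i,1/K)$ which meet $\gamma_z$ cover this connected set. So they contain a chain of at most $J+1$ balls leading from index $j$ to index $0$, in which consecutive balls intersect. By \eqref{PATH}, every index $i$ of the chain satisfies $\mu(B_j)\le CR^M\mu(B_i)$. The Cauchy--Schwarz inequality and \eqref{NEXT} then give
$$\mu(B_j)|g_j-g_0|^2\le CJ^2R^M\mathcal G.$$
Adding \eqref{BALL} and summing over these $j$, we get $\mu(1_{U_R}|g-g_0|^2)\le R^M\mathcal G$ with a larger $M$. Since $|g-g_0|\le\|g\|_\osc$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{L4} and \eqref{TREG}, Theorem \ref{T3}(1) applies with
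$$U=U_{R^M},\qquad K=R^{MM_0},\qquad\alpha=R^M,\qquad r=\mu(W>R).$$
Since $\mu(\Omega\setminus U)\le r$, we obtain \eqref{WR} after enlarging $M$, together with
$$\xi(t)\le\e^{-\lfloor t\rfloor/R^M}+32\,\mu(W>R).$$
For large $t$, the choice $R=t^{1/(2M)}$ gives the stated bound. For bounded $t$ it holds after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The function $E\mapsto\sup_{\{H\le E\}}W$ is tame and finite. By $(T4)$, there are $c,\delta>0$ such that $H\ge cW^\delta-C$ on $\Omega$. In particular $\e^{-H/2}$ is integrable, and
\begin{equation}\label{TAIL}
\mu(W>R)\le C\e^{-cR^\delta/2}.
\end{equation}

\emph{Proof of $(3)$.} Let $j<n$ be the maximum of $\rk$. The open set $\Omega^\circ=\{\rk=j\}$ has full measure, since its complement is contained in the zero set of a nonzero analytic function. By Lemma \ref{L3}, the process started at $z\in\Omega^\circ$ stays in $\Omega^\circ$.

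On $\R\times\Omega^\circ$, the field $\pp_t+X_0$ and the ideal $\II$ span an involutive distribution of constant rank $j+1$. By Frobenius' theorem it defines a foliation. By It\^o's formula, the transverse coordinates of a foliated chart are constant along $(t,Z_t)$ while it stays in that chart. So $(t,Z_t)$ remains on the leaf through $(0,z)$. The time coordinate is a submersion on this leaf. Hence each time slice of the leaf is a countable union of $j$-dimensional submanifolds. It is a $\mu$-null set which carries $P_t(z,\cdot)$.

\emph{Proof of $(2)$.} By analyticity $\mu(\Omega_*)=1$. By Lemma \ref{L3}, the set $\Omega_*$ is tame and invariant for the process. So it has finitely many components, and each of them is invariant because paths are continuous. Theorem \ref{T2} applies on any component $\Omega'$, with the measure $\mu(\cdot\,|\Omega')$ and the weight $W'$ associated with $\Omega'$. It suffices to show that $\mu(\Omega'\cap\{W'>R\})\le CR^{-1/2}$ for large $R$.

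We first check the standard bound
\begin{equation}\label{TUBE}
{\rm Leb}\{z:\ |z|\le S,\ \dist(z,\pp\Omega')\le\vv\}\le CS^{n-1}\vv,\qquad0<\vv\le1\le S.
\end{equation}
The compact tame set $A=\pp\Omega'\cap[-2S,2S]^n$ has empty interior, so it is Lebesgue null by $(T2)$. Choose a cubic grid of mesh $\vv$ with no vertex in $A$. If a closed cube meets $A$, take a face of least dimension which meets $A$. This face has dimension at least $1$, and it contains in its relative interior a whole component of the intersection of $A$ with its affine span.

There are at most $C(S/\vv)^{n-1}$ such affine spans. By $(T2)$, each of them meets $A$ in a bounded number of components. So at most $C(S/\vv)^{n-1}$ cubes meet $A$, which proves \eqref{TUBE}.

Now take $S=R^{1/(2n)}$ and $\vv=2/R$. For large $R$, a point of $\Omega'$ with $W'>R$ satisfies $|z|>S$ or $\dist(z,\pp\Omega')\le\vv$. Since $\e^{-H}$ is bounded, \eqref{TAIL} and \eqref{TUBE} give the required estimate.

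\emph{Proof of $(1)$.} Assume (i). Theorem \ref{T2} and \eqref{TAIL} give both inequalities in \eqref{MAIN}; for the first, take $R$ to be a large multiple of $\log^{1/\delta}(\e+r^{-1})$. Next, apply Theorem \ref{T3}(2) to $P_{t-1/2}f$, where $\|f\|_\osc\le1$ and $t\ge1$. By \eqref{TREG},
$$|P_tf(z)-\mu(f)|^2\le CW(z)^M\e^{H(z)}\xi(t-\tfrac12)\le C\e^{2H(z)}\xi(t-\tfrac12).$$
This gives (iii) with a smaller $a$, the case $t\le1$ being trivial. Clearly (iii) implies (ii).

Finally, assume (ii). By (3), $\Omega_*$ is nonempty, so $\Omega\setminus\Omega_*$ is $\mu$-null. By Lemma \ref{L3}, the process started in this null set never leaves it, which contradicts (ii) unless the set is empty. So (i) holds.
\end{proof}

The lower bounds in Example 1.1 and Remark 1.1 rest on the following observation.

\begin{lem}\label{L5}
Let $f\in C_c^\infty(\Omega)$ satisfy $0\le f\le1$ and $\mu(f>0)\le1/8$. If $t\|Lf\|\le\|f\|/2$, then $\xi(t)\ge\|f\|^2/8$.
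\end{lem}

\begin{proof}
We have $\|P_tf\|\ge\|f\|-t\|Lf\|\ge\|f\|/2$ and $\mu(f)^2\le\|f\|^2/8$.
\end{proof}

\begin{proof}[Proof of Example 1.1]
In all three cases $H$ has compact sublevel sets and $LH$ is bounded above, so the process is non-explosive. The function $\e^{-H}$ is integrable, as in \eqref{TAIL}. Integration by parts gives $\mu(Lf)=0$ for $f\in C_c^\infty(\Omega)$, so $\mu$ is invariant by Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}. In case (A), $\Omega$ is connected because $d\ge2$. Thus $(H)$ holds, and we turn to H\"ormander's condition.

In case (B), it is proved in \cite[Section 4]{CEHR} for controlled graphs, provided that at each point some derivative of $V_{ij}$ of order between $2$ and a fixed bound is nonzero. This holds for polynomials of degree at least $2$. In case (C), it follows by induction from $\pp_1,\pp_2\in\II$ and $[\pp_j,[\pp_{j+1},X_0]]=-\pp_{j+2}$.

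In case (A), $\II$ contains the components of $\pp_{p_1}$, and then those of $\pp_{q_1}=[\pp_{p_1},X_0]+\pp_{p_1}$. Let $\phi(x)=\Phi(|x|)$. Taking repeated brackets of $X_0$ with $\pp_{q_1}$, we see that $\II$ contains, up to multiples of $\pp_{p_1}$, the fields
$$F_\beta=\sum_{j=2}^N\pp_{q_1}^\beta\big\{\nabla\phi(q_j-q_1)\big\}\cdot\pp_{p_j},\qquad|\beta|\ge1.$$
Suppose that $(\zeta_2,\dots,\zeta_N)\in\R^{d(N-1)}$ is orthogonal to all $F_\beta$ at some point. Then all derivatives of positive order of the function
$$x\mapsto\sum_{j=2}^N\zeta_j\cdot\nabla\phi(q_j-x)$$
vanish at $x=q_1$. This function is analytic on the connected set $\R^d\setminus\{q_2,\dots,q_N\}$, so it is constant. But $\Phi'$ is unbounded near $0$, so the function is unbounded near $q_j$ unless $\zeta_j=0$. Hence all $\zeta_j$ vanish.

It follows that locally every $\pp_{p_j}$ is a combination of elements of $\II$ with smooth coefficients. The same is then true of $[\pp_{p_j},X_0]$, which equals $\pp_{q_j}$ for $j\ge2$. So $\Omega_*=\Omega$.

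To prove \eqref{LOW}, we place particle $N$ on a large, nearly circular orbit. Let
$$h_N=\tfrac12(|q_N|^2+|p_N|^2),\qquad\ell=\frac{|q_N|^2|p_N|^2-(q_N\cdot p_N)^2}{h_N^2},$$
and let $H'$ be the energy of the system formed by the first $N-1$ particles. Both $h_N$ and $\ell$ are conserved by the harmonic motion of particle $N$. The function $\ell$ is homogeneous of degree $0$ and equals $1$ on circular orbits.

Choose smooth functions with values in $[0,1]$ as follows: $\chi_1\not\equiv0$ is supported in $(0,1)$; $\chi_2=0$ on $(-\infty,\frac12]$ and $\chi_2=1$ on $[\frac34,\infty)$; $\chi_3=1$ on $(-\infty,\frac1{100}]$ and $\chi_3=0$ on $[\frac1{50},\infty)$. For large $E$, put
$$f=\chi_1(h_N-E)\,\chi_2(\ell)\,\chi_3(H'/E).$$
On the support of $f$ we have $|q_N|^2\ge E/4$ and $|q_i|^2\le E/16$ for $i<N$. There, $H=h_N+H'+O(1)$, and the forces between particle $N$ and the others are $O(E^{-(\kappa+1)/2})$. Consequently $f\in C_c^\infty(\Omega)$, and on its support
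$$\big|L\{\chi_1(h_N-E)\chi_2(\ell)\}\big|\le CE^{-\kappa/2},\qquad\big|L\chi_3(H'/E)\big|\le C1_{\{H'\ge E/100\}}.$$
There is no cross term in $Lf$, because $h_N$ and $\ell$ do not depend on $p_1$. Let
$$\nu=\int_{\{E\le h_N\le E+1\}}\e^{-h_N}\dd q_N\dd p_N.$$
Then $\nu\ge c\e^{-E}$, and $\nu\to0$ as $E\to\infty$. Since $\{\ell\ge\frac34\}$ is a cone with nonempty interior, we get
$$\|f\|^2\ge c\nu,\qquad\mu(f>0)\le C\nu,\qquad\|Lf\|^2\le C\nu\big(E^{-\kappa}+\e^{-E/200}\big).$$
Lemma \ref{L5} gives $\xi(cE^{\kappa/2})\ge c\e^{-E}$ for all large $E$. As $\xi$ is non-increasing, this proves \eqref{LOW}.
\end{proof}

\begin{proof}[Proof of Remark 1.1$(1)$ and $(2)$]
For (1), fix $n$, $m$ and a bound on the degrees. Regard the coefficients of the polynomials, together with $z_0$ and $C_0$, as a parameter $\lambda$. The minors in Lemma \ref{L3} are polynomials in $(z,\lambda)$, so by Hilbert's basis theorem $l$ can be chosen independent of $\lambda$.

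The other exponents in the proof come from Theorem \ref{T3} and from applying $(T4)$ to finitely many functions $F(\cdot,\lambda)$, where $F$ is semialgebraic in $(R,\lambda)$. The graph of $F(\cdot,\lambda)$ lies on a plane algebraic curve of degree bounded independently of $\lambda$. So these exponents are independent of $\lambda$ as well.

For (2), taking $\Phi(r)=r^{-\kappa}$ in \eqref{LOW} shows that $a\le2/\kappa$, where $\kappa$ is arbitrary. Next, let $\mu$ be the standard Gaussian measure on $\R$, and let
$$L=\sigma^2\pp^2+(2\sigma\sigma'-z\sigma^2)\pp,\qquad X_1=\sigma\pp.$$
For both choices of $\sigma$ below, $L(z^2)$ is bounded above, so the process is non-explosive and $\mu$ is invariant.

If $\sigma(z)=z^j$ with $j\ge2$, then $(H)$ holds and $\Omega_*=\R\setminus\{0\}$. A bump function $f$ on $(\vv,2\vv)$ satisfies $\|f\|^2\ge c\vv$ and $\|Lf\|\le C\vv^{2j-2}\|f\|$. By Lemma \ref{L5}, $\xi'(t)\ge ct^{-1/(2j-2)}$ on the component $(0,\infty)$ for large $t$.

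If $\sigma(z)=\e^{-z^2}$, then $L$ is elliptic and analytic. A bump function $f$ on $(R,R+R^{-1})$ satisfies $\|f\|^2\ge cR^{-1}\e^{-R^2/2}$ and $\|Lf\|\le CR^2\e^{-2R^2}\|f\|$. By Lemma \ref{L5}, $\xi(t)\ge ct^{-1/3}$ for large $t$, so \eqref{MAIN} fails.
\end{proof}

\end{document}
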